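\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,{\rm d}}

\title[Hierarchical clustering]{Hierarchical clustering\\ in a diffusive aggregation model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $u_t-\eps\Delta u+\nabla\cdot(u\nabla K\ast u)=0$ on an arbitrarily large two-dimensional torus, where $K$ is the Newtonian kernel softened to a conical tip. The initial density is a stationary random field with correlations of order $|x|^{-2h}$. For every $h$ below an absolute constant, we prove the clustering law predicted by Peebles and by Press and Schechter. At each large time $t$, a fixed fraction of the mass lies in spikes of mass of order $M(t)=\e^{2t/h}$ and radius $\eps/M(t)$, and the fraction in spikes heavier than $m$ is bounded on both sides by exponentials of $-(m/M(t))^h$. Matching upper and lower estimates of $L^p$-norms, in $t$ and $\eps$, follow.
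\end{abstract}

\maketitle

\section{Introduction and motivations}\label{sec:int}

In the equation
$$
u_t-\eps\Delta u+\nabla\cdot(u\nabla K\ast u)=0,
$$
the unknown $u\ge0$ is the density of particles which diffuse and attract each other through the potential $K$. With the Newtonian potential, it is the model of overdamped gravitating matter and the parabolic-elliptic Keller--Segel model of chemotaxis. Its solutions may then blow up \cite{JL92}. Blowup is excluded once the potential is softened so that $\nabla K$ is bounded, as in \cite{DS09}, and aggregation has to be detected by quantitative estimates.

Such estimates were found by Biler, Boritchev, Karch and Lauren\c{c}ot \cite{BBKL21}, who took as a model the theory of Burgers turbulence \cite{B14,B16}. For kernels with a conical tip, they proved that a radial, sufficiently localized solution keeps, on time average, a fixed amount of mass in a ball of radius of order $\eps$. They also determined the order in $\eps$ of its $L^p$-norms. Sobolev norms were treated in \cite{BBKL22} and other tips in \cite{KKL26}, again for radial solutions. These results describe one aggregate, whose position and available mass are prescribed by the data. In applications, the medium is usually extended, random and statistically homogeneous. Many aggregates form and keep merging, and the first question is how heavy they are at a given time.

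Cosmology offers a classical prediction \cite{Pe80,PS74}, which reads as follows for our equation in the plane. In the linear approximation, long waves around the state $u=1$ grow like $\e^t$. Suppose that averages of the initial density over discs of radius $L$ fluctuate by $L^{-h}$. \emph{Assume} that the linear approximation stays valid at the scale $L$ until it predicts fluctuations of order one, although smaller scales have collapsed long before. Then regions of size $\e^{t/h}$ collapse at time $t$, so that the characteristic mass of an aggregate is
\begin{equation}\label{M}
M(t)=\e^{2t/h}.
\end{equation}
Heavier aggregates come from Gaussian large deviations. Those of mass at least $m$ should therefore carry a fraction $\exp(-c(m/M(t))^h)$ of the matter. This is the Press--Schechter cutoff. An assumption of the same kind, the permanence of large eddies, underlies Kolmogorov's law of decay of turbulence \cite{Fr95}.

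Self-similar clustering has been tested extensively by simulation, but it is a hypothesis; see the review \cite{Wh96}. Small values of $h$ have been a particular source of doubt \cite{JB96,Wh96}: many scales then collapse almost simultaneously, and the velocity diverges with the size of the system. Scaling laws are known for the Burgers equation and for one-dimensional sticky particles, where solutions are given by a variational formula, see e.g.~\cite{Be98,LS05,MP07,Mo97,VDFN94}. For chemotaxis, the linear approximation has been justified up to the onset of nonlinear effects \cite{GH10}. Coarsening under short-range attraction is analysed through reduced models in \cite{GGHPS25}. The general method of Kohn and Otto \cite{KO02} bounds coarsening rates from one side only. We know of no proof of the above prediction, for such correlated data, in a self-attracting model in dimension two or higher.

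Here we prove the prediction in dimension two, for all $h$ below an absolute constant. We also show that the aggregates are spikes of the kind detected in \cite{BBKL21}. The estimates are two-sided, hold at each large time, require no symmetry, and are uniform in $\eps$ and in the size of the system.

The main step is a deterministic proof of the assumption made above. We construct a barrier for the local averages of $u-1$ at all positions and scales, and rule out a first contact with it, in the spirit of \cite{KNV07}. Larger scales act on a given one through their accumulated velocity gradient, as in \cite{BC94,Vi98}. Collapsed scales are controlled by the sign of $u$ and the symmetrization of \cite{De91,SS01}. The point is to find a barrier which absorbs both effects and still has the exact linear growth rate. The formation of spikes is then proved with truncated moments, following the approach of \cite{BBKL21,SS01}.

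\section{Main results}\label{sec:mr}

Let $\T=\R^2/P\Z^2$ with $P\ge1$. Functions on $\T$ are identified with periodic functions on $\R^2$. For $\eps\in(0,1]$ we study the problem
\begin{align}
u_t-\eps\Delta u+\nabla\cdot(u\nabla K\ast u)&=0,&&x\in\T,\ t>0,\label{eq}\\
u(x,0)&=u_0(x),&&x\in\T,\label{ini}
\end{align}
where
\begin{equation}\label{u0}
u_0\in L^\infty(\T),\qquad u_0\ge0,\qquad P^{-2}\int_\T u_0\dd x=1.
\end{equation}
We assume that $K(x)=k(|x|)$ with $k\in C^1(0,\infty)$ and that, for some $\kappa>0$,
\begin{equation}\label{K}
\kappa\le-k'(r)\le\frac1{2\pi}\quad\text{for }r\le1,\qquad -k'(r)=\frac1{2\pi r}\quad\text{for }r\ge1.
\end{equation}
These kernels belong to the class considered in \cite{BBKL21}.

Fix a smooth, radial, nonincreasing function $\chi$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$, and put $\chi_\lambda=\chi(\cdot/\lambda)$. Convolutions with periodic functions are principal values: $\nabla K\ast u=\lim_{\lambda\to\infty}(\chi_\lambda\nabla K)\ast u$.

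\begin{rem}\label{rem:wp}
Let $E(x)=-\frac1{2\pi}\log|x|$ and $J=\nabla K-\nabla E$. The field $J$ is odd, vanishes for $|x|>1$, and satisfies $|J(x)|\le1/|x|$. Moreover, $\nabla E\ast u$ is the gradient of the periodic solution of $-\Delta c=u-1$. Thus \eqref{eq} is the model of \cite{JL92} with a softened interaction. The periodized force is bounded, so the usual construction gives a unique global solution. It is nonnegative, conserves mass, and is bounded on bounded time intervals.
\end{rem}

We now describe the random data. Let $Z$ be a real, centred, stationary Gaussian field on $\T$ with covariance $P^{-2}\sum_\xi S(\xi)\e^{i\xi\cdot(x-y)}$, where $\xi\in\frac{2\pi}P\Z^2$. We assume that, for some $h,\alpha\in(0,1)$,
\begin{equation}\label{S}
\alpha\le S(\xi)\,\big(|\xi|+P^{-1}\big)^{2-2h}(1+|\xi|)^4\le\alpha^{-1}.
\end{equation}
This is the power spectrum $|\xi|^{2h-2}$, cut off at the unit scale. A density has to be nonnegative, so we fix an odd, nondecreasing, Lipschitz function $f:\R\to[-\frac12,\frac12]$, $f\not\equiv0$, and take
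\begin{equation}\label{data}
u_0=1+f(Z)-P^{-2}\int_\T f(Z)\dd x.
\end{equation}
Concentration is measured by the \emph{mass function}
$$
\cF(m,r,t)=\EE\bigg[P^{-2}\int_\T u(x,t)\,\mathbf 1\Big\{\int_{B(x,r)}u(y,t)\dd y\ge m\Big\}\dd x\bigg].
$$
It is the probability that a randomly chosen particle has mass at least $m$ within distance $r$.

\begin{thm}[The clustering law]\label{main}
There is an absolute constant $h_*>0$ with the following property. Let $0<h\le h_*$, assume \eqref{K}--\eqref{data}, and let $M(t)$ be given by \eqref{M}. There exist positive numbers $c_*$, $C_*$, $t_*$, depending only on $h$, $\kappa$, $\alpha$, $f$, such that
\begin{equation}\label{PS}
\exp\Big(-C_*\Big(\frac m{M(t)}\Big)^h\Big)\le\cF(m,r,t)\le C_*\exp\Big(-c_*\Big(\frac m{M(t)}\Big)^h\Big)
\end{equation}
for all $\eps\in(0,1]$, $P\ge1$, $t\ge t_*$, and all $m$, $r$ satisfying
$$
M(t)\le m\le c_*P^2,\qquad \frac{C_*\eps}m\le r\le c_*\sqrt m.
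$$
\end{thm}

In particular, a fixed fraction of the mass lies in spikes of radius of order $\eps/M(t)$ and of mass between $M(t)$ and a constant multiple of $M(t)$. This remains so until $M(t)$ is comparable to the total mass $P^2$. These spikes determine the size of the Lebesgue norms.

\begin{cor}\label{Lp}
Let $p\in(1,\infty)$. In the setting of Theorem~\ref{main}, there is $C_p$, depending only on $p$, $h$, $\kappa$, $\alpha$, $f$, such that
$$
\frac1{C_p}\Big(\frac{\e^{6t/h}}{\eps^2}\Big)^{p-1}\le\EE\Big[P^{-2}\int_\T u(x,t)^p\dd x\Big]\le C_p\Big(\frac{\e^{6t/h}}{\eps^2}\Big)^{p-1}
$$
whenever $t\ge t_*$ and $M(t)\le c_*P^2$.
\end{cor}

Behind both results is the validity of the linear approximation after the collapse of small scales. To state it, let $\cT(x,\lambda)$ be the set of $\varphi\in W^{3,\infty}(\R^2)$ which vanish outside $B(x,\lambda)$ and satisfy $\|D^3\varphi\|_\infty\le\lambda^{-3}$. For $L\ge1$ and $x_0\in\R^2$ put
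\begin{gather*}
[w]_{x,\lambda}=\sup_{\varphi\in\cT(x,\lambda)}\frac1{\lambda^2}\Big|\int\varphi w\Big|,\qquad
\theta_L(x,\lambda)=\Big(\frac{L+|x|+\lambda}{L^{1/2}\lambda^{3/2}}\Big)^h,\\
\|w\|_{x_0,L}=\sup_{x\in\R^2,\ \lambda>0}\frac{[w]_{x_0+x,\lambda}}{\theta_L(x,\lambda)}.
\end{gather*}
We have $\theta_L\ge\lambda^{-h}$. The excess leaves room for large fluctuations away from the point $x_0$ and the scale $L$. If $w$ is periodic and has mean zero, then
\begin{equation}\label{per}
[w]_{x,\lambda}\le C\|w\|_\infty\min\{1,P/\lambda\},
\end{equation}
so $\|w\|_{x_0,L}$ is bounded uniformly in $x_0$ and $L$.

Long waves sweep the smaller structures along, and we follow this motion. For $\lambda\ge1$ let
$$
F_\lambda=(1-\chi_\lambda)\nabla K,\qquad V_\lambda=F_\lambda\ast u,
$$
and let $X_\lambda(t;x_0)$ solve $X'=V_\lambda(X,t)$, $X(0)=x_0$.

\begin{thm}[Permanence of large scales]\label{perm}
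Let $0<h\le h_*$ and assume \eqref{u0}--\eqref{K}. There are $c_0,C_0>0$, depending only on $h$, such that the following holds for all $x_0\in\R^2$, $L\ge1$ and $t\ge0$. If
\begin{equation}\label{A}
A_L(x_0,t)\equiv\big(1+\|u_0-1\|_{x_0,L}\big)\,\e^tL^{-h}\le c_0,
\end{equation}
then
$$
\Big[u\big(\cdot+X_L(t;x_0),t\big)-1-\e^t\big(u_0(\cdot+x_0)-1\big)\Big]_{0,L}\le C_0\,A_L(x_0,t)^2.
$$
\end{thm}

For the data \eqref{data}, the norm in \eqref{A} has a Gaussian tail, uniformly in $x_0$, $L$ and $P$ (Lemma~\ref{gauss}). So Theorem~\ref{perm} applies with high probability at every scale $L\gg\e^{t/h}$.

\begin{rem}\label{rem:scope}
The number $h_*$ can be computed from Section~\ref{sec:up}, and it is small. The heuristics suggest \eqref{M} in a much wider range, which includes white noise; we do not prove this. The upper estimates use only the upper bound on $S$. Hence they hold, with $h_*$ in place of $h$, for all less correlated fields, and $M(t)$ can never be replaced by a superexponential function. The dimension enters through the boundedness of $|x||\nabla E(x)|$, which fails in $\R^3$.
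\end{rem}

Section~\ref{sec:up} contains the barrier argument. In Section~\ref{sec:conc} we show that a slight excess of density at the scale $L$ produces a spike of mass of order $L^2$, whatever happens at smaller scales. Both sections are deterministic. The random data are studied in Section~\ref{sec:rand}, and the proofs are completed in Section~\ref{sec:proof}.

\subsection*{Notation}
$B(x,r)$ is the open disc in $\R^2$, and $B_r=B(0,r)$. Integrals without a domain are over $\R^2$. We put $\varrho_\lambda=\nabla\chi_\lambda\cdot\nabla E$. This is a radial mollifier at the scale $\lambda$, and $F_\lambda=\varrho_\lambda\ast\nabla E$ for $\lambda\ge1$ by Newton's theorem. The constants $c$, $C$ are absolute in Section~\ref{sec:up}. They may depend on $h$, $\kappa$ in Section~\ref{sec:conc}, and also on $\alpha$, $f$ afterwards. They never depend on $\eps$, $P$, $L$ or time.

\section{Upper estimates at large scales}\label{sec:up}

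Fix $L\ge1$ and $T>0$, and write $\theta=\theta_L$. We shall compare $u$ with a \emph{reference solution} $v$ on $[0,T]$, of one of two kinds. Either $v\equiv1$, and then we put $a\equiv0$ and $\bar a=0$. Or $10L\le P$, and $v$ is a smooth, even, nonnegative, periodic solution of
\begin{equation}\label{inv}
v_t+\nabla\cdot(v\nabla E\ast v)=0
\end{equation}
with mean $1$, such that $v=1$ outside $P\Z^2+B_{3L}$ and
\begin{equation}\label{ref}
L^j|D^j(v-1)|+L^{j-1}|D^j\nabla E\ast v|\le a(t)\qquad\text{for }j=0,1.
\end{equation}
Here $a$ is continuous and $\max a+\int_0^Ta\dd t\le\bar a$. The second kind is needed only in Section~\ref{sec:conc}.

Fix $x_0$, let $X=X_L(\cdot\,;x_0)$, and define
$$
w(x,t)=u(x+X(t),t)-v(x,t),\qquad U_\lambda=F_\lambda\ast w,\qquad\omega=1+\|w(0)\|_{0,L}.
$$
Since $v$ is even, $X'(t)=U_L(0,t)$.

\begin{thm}\label{barrier}
There is an absolute constant $h_*\in(0,\frac12)$ such that for $0<h\le h_*$ the following holds with $c_1,C_1>0$ depending only on $h$ and $\bar a$. If $t\in[0,T]$ and $\omega\e^t\max\{\theta(x,\lambda),\theta(0,L)\}\le c_1$, then $\lambda\ge1$ and
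$$
[w(t)]_{x,\lambda}+\frac{|U_\lambda(x,t)-U_L(0,t)|}{L+|x|+\lambda}\le C_1\,\omega\e^t\,\theta(x,\lambda).
$$
\end{thm}

We begin by defining the barrier. Let
$$
G(q)=\frac{h^{3/2}q}{(1-q)^2},\qquad0\le q<1,
$$
and let $G(q_*)=1$. For small $h$ we have $q_*\ge\frac12$, and so $1-q_*\ge h^{3/4}/\sqrt2$. With a number $N=N(h,\bar a)\ge0$ to be chosen, put
\begin{gather*}
q(x,\lambda,t)=h^{-3/2}\,\omega\exp\Big(t+N\int_0^ta\Big)\theta(x,\lambda),\\
g=G(\min\{q,q_*\}),\qquad\tau(x,\lambda,t)=\int_\lambda^\infty g(x,\mu,t)\frac{\dd\mu}\mu.
\end{gather*}
We call $(x,\lambda)$ \emph{admissible} at time $t$ if $q(x,\lambda,t)\le q_*$. This is the case whenever $g<1$. The function $q$ increases with $t$ and $|x|$, and decreases with $\lambda$. Our aim is to prove that $[w]\le g$ at admissible pairs. The quantity $\tau$ will bound the velocity gradient created by the scales above $\lambda$.

For $q\le q_*$ and small $h$,
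$$
\frac{qG'(q)}{G(q)}=1+\frac{2q}{1-q}\le3h^{-3/4}\le\frac1{3h}.
$$
Hence multiplying $\theta^{1/h}$ by a factor $s\ge1$ multiplies $g$ by at most $s^{1/3}$. Omitting $t$, we obtain the slow variation property
\begin{equation}\label{slow}
g(y,\mu)\le3(\lambda/\mu)^{1/2}g(x,\lambda)\qquad\text{for }|y-x|\le20\lambda,\ \mu\le\lambda.
\end{equation}
Next, $\partial\log q/\partial\log\lambda\le-h/2$, so at an admissible pair
$$
\tau\le\frac2h\int_0^qG(q')\frac{\dd q'}{q'}=\frac{2h^{1/2}q}{1-q}.
$$
Together with \eqref{slow} and $\theta\ge\lambda^{-h}$, this gives, at admissible pairs,
\begin{equation}\label{tau}
\lambda^{-h}\le g\le1,\qquad\frac23g\le\tau\le\frac{2g}h,\qquad h\tau\le3h^{3/4},\qquad\frac{qG'(q)}{G(q)}\ge1+h^{-1/2}\tau.
\end{equation}
In particular $\lambda\ge1$. The large factor $h^{-1/2}$ in the last inequality will absorb the nonlinearity.

In the next three lemmas the time is fixed, and $\beta=1+a(t)$, so that $v\le\beta$. We assume that
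\begin{equation}\label{H}
(0,L)\text{ is admissible,\quad and\quad}[w]_{y,\mu}\le g(y,\mu)\text{ for all admissible }(y,\mu).
\end{equation}
We fix an admissible pair $(x,\lambda)$ and write
$$
g=g(x,\lambda),\qquad\tau=\tau(x,\lambda),\qquad R=L+|x|+\lambda,\qquad\ell=10g^2\lambda.
$$
By \eqref{tau}, $\ell\ge1$. By \eqref{slow},
\begin{equation}\label{adm}
(y,\mu)\text{ is admissible whenever }|y-x|\le20\lambda\text{ and }\ell\le\mu\le\lambda.
\end{equation}
Below the scale $\ell$ we shall use only the sign of $u$.

\begin{lem}\label{lip}
We have
\begin{equation}\label{mass}
\int_{B(x,\rho)}|w|\le C\beta\rho^2\qquad\text{for all }\rho\ge\lambda.
\end{equation}
Moreover, every Lipschitz function $\psi$ vanishing outside $B(x,8\lambda)$ satisfies
\begin{equation}\label{liptest}
\Big|\int\psi w\Big|\le C\beta\lambda^3g\,\|\nabla\psi\|_\infty.
\end{equation}
\end{lem}

\begin{proof}
Since $u\ge0$, we have $|w|\le w+2v$. The pair $(x,2\rho)$ is admissible, so testing with $\chi_\rho(\cdot-x)$ gives \eqref{mass}.

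Let $\|\nabla\psi\|_\infty=1$. If $\ell\ge\lambda$, then $g\ge10^{-1/2}$ and \eqref{liptest} follows from \eqref{mass}. Otherwise let $\mu_j=2^{-j}\lambda$, choose $n$ with $\ell\le\mu_n<2\ell$, and write
$$
\psi=\sum_{j=0}^n\psi_j+(\psi-\varrho_{\mu_n}\ast\psi),\qquad\psi_0=\varrho_\lambda\ast\psi,\quad\psi_j=(\varrho_{\mu_j}-\varrho_{\mu_{j-1}})\ast\psi.
$$
We have $|D^i\psi_j|\le C\mu_j^{1-i}$ for $i\le3$. A partition of unity splits $\psi_j$ into at most $C(\lambda/\mu_j)^2$ functions from the sets $C\mu_j\cT(y,\mu_j)$ with $|y-x|\le11\lambda$. By \eqref{H}, \eqref{adm} and \eqref{slow},
$$
\Big|\int\psi_jw\Big|\le C\lambda^2\mu_j(\lambda/\mu_j)^{1/2}g=C2^{-j/2}\lambda^3g.
$$
The remainder is bounded by $C\ell$. By \eqref{mass}, it contributes at most $C\beta\lambda^2\ell\le C\beta\lambda^3g$.
\end{proof}

For $\mu\ge1$ let $H_\mu=(\mu\partial_\mu\chi_\mu)\nabla K$. This field is odd, is supported in $\{\mu\le|z|\le2\mu\}$, and satisfies $|D^jH_\mu|\le C\mu^{-1-j}$ for $j\le2$. Moreover, $F_\lambda=\int_\lambda^\infty H_\mu\dd\mu/\mu$.

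\begin{lem}\label{vel}
We have $|\nabla U_\lambda|\le C\beta\tau$ on $B(x,4\lambda)$, and $|U_\lambda(x)-U_L(0)|\le C\beta R\tau$.
\end{lem}

\begin{proof}
For $\mu\ge\lambda$, inequality \eqref{liptest} at the pair $(x,\mu)$ gives
$$
|H_\mu\ast w|+\mu|\nabla H_\mu\ast w|\le C\beta\mu\,g(x,\mu)\qquad\text{on }B(x,4\mu).
$$
Integration in $\mu$ proves the first claim. It also bounds $|U_\lambda(x)-U_R(x)|$ and $|U_R(x)-U_R(0)|$ by $C\beta R\tau$. Finally, the same inequality at the pairs $(0,\mu)$, $\mu\ge L$, and \eqref{slow} give
$$
|U_R(0)-U_L(0)|\le C\beta\int_L^Rg(0,\mu)\dd\mu\le C\beta R\,g(0,R),
$$
and $g(0,R)\le g\le\frac32\tau$.
\end{proof}

We now differentiate a local average of $w$, letting the test function move with the velocity
$$
\Xi=U_\lambda(x)-U_L(0)+(\nabla K\ast v)(x).
$$
By \eqref{ref}, $|\nabla K\ast v|\le CaL$ and $|\nabla(\nabla K\ast v)|\le Ca$. Hence, by Lemma~\ref{vel},
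\begin{equation}\label{Xi}
|\Xi|\le CR(\beta\tau+a).
\end{equation}

\begin{lem}\label{deriv}
For every $\varphi\in\cT(x,\lambda)$,
$$
\Big|\int\varphi w_t-\int w\,\Xi\cdot\nabla\varphi-\int\varphi w\Big|\le C\beta^2\lambda^2(g+a)\tau.
$$
\end{lem}

\begin{proof}
Put $U=\nabla K\ast w-U_L(0)$. We subtract \eqref{inv} from equation \eqref{eq}, written in the moving frame, and use $\int\nabla\varphi\cdot(\nabla E\ast w)=\int\varphi w$. The expression to be estimated becomes $I_1+\dots+I_5$, where
\begin{align*}
I_1&=\int w\,\nabla\varphi\cdot\big((\chi_\lambda\nabla K)\ast w\big),\\
I_2&=\int w\,\nabla\varphi\cdot\big(U_\lambda-U_\lambda(x)+\nabla K\ast v-(\nabla K\ast v)(x)\big),\\
I_3&=\int\nabla\varphi\cdot(J\ast w)+\eps\int w\Delta\varphi,\\
I_4&=\int v\,\nabla\varphi\cdot\big(J\ast(v-1)\big)+\eps\int(v-1)\Delta\varphi,\qquad
I_5=\int(v-1)\nabla\varphi\cdot U.
\end{align*}

\emph{The small scales.} Let $\ell'=\min\{\ell,\lambda\}$. By symmetrization,
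$$
I_1=\frac12\iint\big(\nabla\varphi(y)-\nabla\varphi(y')\big)\cdot\Big(\chi_{\ell'}\nabla K+\int_{\ell'}^\lambda H_\mu\frac{\dd\mu}\mu\Big)(y-y')\,w(y)w(y')\dd y\dd y'.
$$
Only $y,y'\in B(x,3\lambda)$ contribute. In the term with $\chi_{\ell'}\nabla K$, the kernel is bounded by $C\lambda^{-2}$, because $|z||\nabla K(z)|\le1$, and it vanishes for $|y-y'|>2\ell'$. By \eqref{mass} and \eqref{adm}, $\int_{B(y,2\ell')}|w|\le C\beta\ell'^2$. So this term is at most $C\beta^2\ell^2\le C\beta^2\lambda^2g^2$.

For $\ell\le\mu\le\lambda$, a partition of unity in $y$ splits the kernel containing $H_\mu$ into at most $C(\lambda/\mu)^2$ pieces $\Psi_i$. Each is supported in $B(y_i,3\mu)^2$ with $|y_i-x|\le4\lambda$, and $|\nabla_y\nabla_{y'}\Psi_i|\le C\lambda^{-2}\mu^{-2}$. We apply \eqref{liptest} at $(y_i,\mu)$, first to $\nabla_y\Psi_i(y,\cdot)$ and then in the variable $y$. With \eqref{slow}, this gives
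$$
\Big|\iint\Psi_i\,w(y)w(y')\dd y\dd y'\Big|\le C\beta^2\mu^6g(y_i,\mu)^2\lambda^{-2}\mu^{-2}\le C\beta^2g^2\mu^3/\lambda.
$$
The sum over $i$ is at most $C\beta^2g^2\lambda\mu$. Integrating in $\dd\mu/\mu$, we conclude that $|I_1|\le C\beta^2\lambda^2g^2$.

\emph{The large scales.} By Lemma~\ref{vel}, the function multiplying $w$ in $I_2$ has Lipschitz constant at most $C(\beta\tau+a)/\lambda$. Hence $|I_2|\le C\beta\lambda^2g(\beta\tau+a)$.

\emph{Diffusion and softening.} We have $I_3=\int w\big(\eps\Delta\varphi-\sum_iJ_i\ast\partial_i\varphi\big)$. Since $\int J=0$, the function in brackets has Lipschitz constant at most $C\lambda^{-3}$. So $|I_3|\le C\beta g$. Clearly $|I_4|\le C\beta a\lambda$. Both bounds suffice, because $\lambda^{-1}\le g\le\frac32\tau$.

\emph{The term $I_5$.} It is present only if $v\not\equiv1$. Let first $\lambda\le L$. Then $I_5=0$ unless $x$ is within $4L$ of $P\Z^2$. Translating $x$ into $B_{4L}$ by a period does not increase $|x|$, so we may assume $R\le6L$. Write $U=(\chi_\lambda\nabla K)\ast w+(U_\lambda-U_L(0))$. In the first part we move the convolution onto $(v-1)\nabla\varphi$. As $\|\chi_\lambda\nabla K\|_1\le C\lambda$, the resulting test function has Lipschitz constant at most $Ca/\lambda$, and \eqref{liptest} gives the bound $C\beta a\lambda^2g$. In the second part we integrate by parts and use Lemma~\ref{vel}, which gives $C\beta a\lambda^2\tau$.

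If $\lambda>L$, then $(v-1)\nabla\varphi$ is a sum of at most $C(\lambda/L)^2$ fields. Each is supported in a translate of $B_{3L}$ by a period and has Lipschitz constant at most $Ca/(\lambda L)$. We translate it to the origin and write $U=(\chi_L\nabla K)\ast w+(U_L-U_L(0))$. By Lemmas~\ref{lip} and~\ref{vel} at $(0,L)$, it contributes at most $C\beta aL^3\tau(0,L)/\lambda$. By \eqref{slow}, $\tau(0,L)\le3(\lambda/L)^{1/2}\tau$. Thus $|I_5|\le C\beta a\lambda^2\tau$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{barrier}]
We choose $c_1$ below so that the hypothesis of the theorem implies $q\le\frac12$ at $(x,\lambda,t)$ and at $(0,L,t)$. Decreasing $T$, we may therefore assume that $(0,L)$ is admissible on $[0,T]$. We claim that
\begin{equation}\label{claim}
[w(t)]_{x,\lambda}<g(x,\lambda,t)\qquad\text{for all }t\in[0,T]\text{ and all admissible }(x,\lambda).
\end{equation}
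This holds at $t=0$, where $g\ge h^{3/2}q=\omega\theta$. By \eqref{per} and \eqref{tau}, it also holds for all sufficiently large $\lambda$. Admissible pairs with bounded $\lambda$ have bounded $|x|$. The set $\cT(0,1)$ is compact in $C^2$, so $[w(t)]_{x,\lambda}$ is continuous in $(x,\lambda,t)$ and the supremum defining it is attained.

Consequently, if \eqref{claim} fails, it fails at a first time $t_0>0$. A pair admissible at $t_0$ is admissible earlier, so \eqref{H} holds at $t_0$. There are an admissible $(x,\lambda)$ and $\varphi\in\cT(x,\lambda)$ with $\int\varphi w(t_0)=\lambda^2g$. Put
$$
\Phi(t)=\lambda^{-2}\int\varphi\big(y-(t-t_0)\Xi\big)w(y,t)\dd y,\qquad\tilde q(t)=q\big(x+(t-t_0)\Xi,\lambda,t\big).
$$
By \eqref{Xi} and \eqref{tau}, the left derivative of $\log\tilde q$ at $t_0$ is at least
$$
1+Na-h|\Xi|/R\ge1-Ch\tau+(N-C)a.
$$
For small $h$ we have $Ch\tau\le\frac14\min\{1,h^{-1/2}\tau\}$. If $N\ge C$, the moving pair is thus admissible for $t$ slightly less than $t_0$. So $\Phi(t)<G(\tilde q(t))$ for such $t$, with equality at $t_0$. Comparing left derivatives and using the last inequality in \eqref{tau}, we get
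\begin{align*}
\Phi'(t_0)&\ge g\,(1+h^{-1/2}\tau)\big(1-Ch\tau+(N-C)a\big)\\
&\ge g+\tfrac12h^{-1/2}g\tau+(N-C)\,a\,g(1+\tau).
\end{align*}
On the other hand, $\beta^2\le1+(2+\bar a)a$ and $\tau\le2g/h$, so Lemma~\ref{deriv} gives
$$
\Phi'(t_0)\le g+Cg\tau+C'(h,\bar a)\,a\,g(1+\tau),
$$
where $C$ is absolute. We fix $h_*$ so small that $\frac12h_*^{-1/2}>C$ and that the previous smallness conditions hold. Then we take $N=C+C'(h,\bar a)$. The two inequalities are now incompatible, and \eqref{claim} follows.

Finally, $q\le h^{-3/2}\e^{N\bar a}\omega\e^t\theta$, so we may take $c_1=\frac12h^{3/2}\e^{-N\bar a}$. For $q\le\frac12$ we have $g+\tau\le Cq$. The theorem follows from \eqref{claim} and Lemma~\ref{vel}.
\end{proof}

Given $T$, we say that $x_0$ is \emph{$L$-regular} if $A_L(x_0,T)\le c_0$, where $A_L$ is defined in \eqref{A}. We now fix $c_0$.

\begin{cor}\label{reg}
There is $c_0=c_0(h)\le\frac14h^{3/2}$ such that the following holds. If $x_0$ is $L$-regular and $X=X_L(\cdot\,;x_0)$, then $L\ge2$, and:
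\begin{itemize}
\item[(a)] for $t\in[0,T]$, we have $\int_{B(X(t),20L)}u(t)\le CL^2$, and $|V_L-X'(t)|\le L$ on $B(X(t),20L)$;
\item[(b)] a trajectory of $V_L$ or of $V_{L/2}$ which is within $5L$ of $X$ at some time in $[0,T]$ is within $6L$ of $X$ on all of $[0,T]$.
\end{itemize}
\end{cor}

\begin{proof}
We have $L^h\ge1/c_0$. Apply Theorem~\ref{barrier} with $v\equiv1$, noting that $\theta(x,\lambda)\le CL^{-h}$ for $|x|\le20L$ and $\lambda\ge L/2$. For small $c_0$ we get $[w(t)]_{0,40L}\le1$, and
$$
|V_\lambda(X(t)+x,t)-X'(t)|\le L\e^{t-T}\qquad\text{for }|x|\le20L,\ \lambda\in\{L/2,L\}.
$$
This gives (a), and (b) follows by integration in time.
\end{proof}

\section{Concentration of solutions}\label{sec:conc}

From now on $0<h\le h_*$. We first describe a collapsing radial solution of \eqref{inv} in the plane, using the mass coordinate as in \cite{BGL12}. Fix a radial $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ for $|x|\le1$, $\zeta<1$ for $|x|>1$, and $\int\zeta=0$. Put $n(\sigma)=2\int_0^\sigma\zeta(r)r\dd r$. For $t<0$ define
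$$
\cV(x,t)=\frac1{1-\e^t\zeta(\sigma)},\qquad\text{where }\ |x|^2=\sigma^2-\e^tn(\sigma).
$$
Since $\partial|x|^2/\partial\sigma^2=1-\e^t\zeta(\sigma)>0$, this is a smooth change of variables in the plane. The circle with label $\sigma$ encloses the mass $\pi\sigma^2$. It moves with the velocity $-(\sigma^2-|x|^2)/(2|x|)$, which is the radial component of $\nabla E\ast(\cV-1)$. Hence $\cV$ solves \eqref{inv}.

Both $\cV-1$ and the velocity vanish outside $B_3$, and they depend smoothly on the parameter $\e^t\in[0,1)$. So their $C^3$-norms are at most $C(\delta)\e^t$ for $t\le-\delta$. Finally, $n(1)=1$ and $n(\sigma)<\sigma^2$ for $\sigma>1$, whence
\begin{equation}\label{V}
\int_{B_{\sqrt\delta}}\cV(x,-\delta)\dd x\ge\pi,\qquad\lim_{r\to0}\ \sup_{t<0}\int_{B_r}\cV(x,t)\dd x=\pi.
\end{equation}

\begin{thm}\label{spike}
There are $s,\eta\in(0,1)$ and $\Lambda,C_2\ge1$, depending only on $h$ and $\kappa$, with the following property. Let $T\ge2$ and $1\le L\le P/10$, and let $v$ be the periodic function equal to $\cV(x/L,t-T+s)$ for $x\in[-\frac P2,\frac P2]^2$. Suppose that $u_0$ satisfies \eqref{u0} and
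\begin{equation}\label{close}
\big(1+\|u_0(\cdot+x_0)-v(\cdot,0)\|_{0,L}\big)\,\e^TL^{-h}\le\eta.
\end{equation}
Then $x_0$ is $\Lambda L$-regular, and there is a disc $\mathcal B\subset B(X_{\Lambda L}(T;x_0),5\Lambda L)$ of radius $C_2\eps L^{-2}\le1$ such that
$$
\int_{\mathcal B}u(x,T)\dd x\ge L^2.
$$
\end{thm}

\begin{proof}
The parameters are chosen in the following order: $\Lambda$ in Step~1; $\gamma_1$ and $C_2$ in Step~4; then a small number $\gamma$. Next, by \eqref{V}, we take $r\le1/16$ such that $\int_{B_{16r}}\cV\le\pi+\gamma^5$ for all $t<0$, and we put
$$
s=\gamma^4r^2,\qquad\delta=\gamma^5r^2,\qquad T_0=T-s-\delta,\qquad R=rL.
$$
The number $\eta$ is chosen last. Since \eqref{close} implies $L^h\ge1/\eta$, we may assume that $L$ is large in terms of all the other parameters. The constants $C$ do not depend on $\gamma_1$, $C_2$, $\gamma$, $r$, $\eta$.

\medskip
\noindent\emph{Step 1: the surroundings.} The function $v(\cdot,0)-1$ is bounded by $C\e^{-T}$ and has zero integral over $B_{3L}$. Hence
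$$
[v(\cdot,0)-1]_{x,\lambda}\le C\e^{-T}\min\{1,L/\lambda\}\le C\e^{-T}L^h\,\theta_{\Lambda L}(x,\lambda).
$$
Also $\theta_{\Lambda L}\ge\Lambda^{-h/2}\theta_L$. Therefore $A_{\Lambda L}(x_0,T)\le\eta+C\Lambda^{-h}$. We fix $\Lambda$ with $C\Lambda^{-h}\le c_0/2$. Then $x_0$ is $\Lambda L$-regular for $\eta\le c_0/2$.

\medskip
\noindent\emph{Step 2: collapse up to the time $T_0$.} The function $v$ is a reference solution on $[0,T_0]$, with $\bar a$ depending only on $\delta$. We apply Theorem~\ref{barrier} and test $w(T_0)$ with $\chi_{\sqrt\delta L}$ and $\chi_{8R}$. For small $\eta$, the function $\tilde u=u(\cdot+X_L(T_0;x_0),T_0)$ then satisfies, by \eqref{V},
\begin{equation}\label{T0}
\int_{B_{2\sqrt\delta L}}\tilde u\ge(\pi-\gamma^5)L^2,\qquad\int_{B_{8R}}\tilde u\le(\pi+2\gamma^5)L^2.
\end{equation}
The difference $d=X_{\Lambda L}(\cdot\,;x_0)-X_L(\cdot\,;x_0)$ solves
$$
d'=U_{\Lambda L}(d)-U_L(0)+(\varrho_{\Lambda L}\ast\nabla E\ast v)(d),\qquad d(0)=0.
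$$
The last field vanishes at the origin and has Lipschitz constant at most $a(t)$. By Theorem~\ref{barrier}, $|d'|\le C(\delta)\eta L\e^{t-T}+a|d|$ as long as $|d|\le\Lambda L$. For small $\eta$, the Gronwall lemma yields $|d(T_0)|\le\Lambda L$.

For $t\in[T_0,T]$ let $\bar u(x,t)=u(x+X_{\Lambda L}(t;x_0)-d(T_0),t)$, so that $\bar u(T_0)=\tilde u$. It solves
\begin{equation}\label{ubar}
\bar u_t-\eps\Delta\bar u+\nabla\cdot\big(\bar u\,((\chi_{\Lambda L}\nabla K)\ast\bar u+W)\big)=0.
\end{equation}
By Step~1 and Corollary~\ref{reg}(a), $|W|\le CL$ on $B_L$ and $\int_{B_{3\Lambda L}}\bar u\le CL^2$. For $\varphi\in C^2$ supported in $B_L$ we have
\begin{equation}\label{weak}
\begin{split}
\frac{\rm d}{{\rm d}t}\int\varphi\bar u={}&\int(\eps\Delta\varphi+W\cdot\nabla\varphi)\bar u\\
&+\frac12\iint\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot(\chi_{\Lambda L}\nabla K)(x-y)\,\bar u(x)\bar u(y)\dd x\dd y.
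\end{split}
\end{equation}

\medskip
\noindent\emph{Step 3: from the scale $L$ to the scale $1$.} For $\varphi=\chi_{\gamma R/2}$ and for $\varphi=\chi_{4R}$, the right-hand side of \eqref{weak} is bounded by $CL^2/(\gamma r)^2$. As $T-T_0\le2s$, these two integrals change by at most $C\gamma^2L^2$. For small $\gamma$, we deduce from \eqref{T0} that
\begin{equation}\label{core}
\int_{B_{\gamma R}}\bar u\ge(\pi-2\gamma)L^2,\qquad\int_{B_{4R}}\bar u\le(\pi+2\gamma)L^2\qquad\text{on }[T_0,T].
\end{equation}

Now take $\varphi=|x|^2\chi_R$. By \eqref{T0}, $\int\varphi\bar u(T_0)\le C\gamma^5r^2L^4=C\gamma sL^4$. In the double integral in \eqref{weak}, including the factor $\frac12$, the kernel is bounded by $C$. We distinguish three types of pairs; the others do not contribute.
\begin{itemize}
\item If both points lie in $B_{\gamma R}$, the kernel is $|x-y|k'(|x-y|)\le-\kappa\min\{|x-y|,1\}$.
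\item Pairs with a point in $B_{4R}\setminus B_{\gamma R}$ contribute at most $C\gamma L^4$, by \eqref{core}.
\item If one point lies in $B_{\gamma R}$ and the other outside $B_{4R}$, the kernel is at most $C\gamma$.
\end{itemize}
The single integral in \eqref{weak} is at most $CL^2+C\gamma L^4$. For large $L$ we arrive at
$$
\frac{\rm d}{{\rm d}t}\int\varphi\bar u\le-\kappa\int_{B_{\gamma R}}\int_{B_{\gamma R}}\min\{|x-y|,1\}\,\bar u(x)\bar u(y)\dd x\dd y+C\gamma L^4.
$$
Since $\varphi\ge0$, the double integral is at most $C\gamma L^4$ at some time $t_1\in[T_0,T_0+s/2]$. By \eqref{core}, there is $y_1\in B_{\gamma R}$ with
\begin{equation}\label{t1}
\int_{B_{\gamma R}}\min\{|x-y_1|,1\}\,\bar u(x,t_1)\dd x\le C\gamma L^2.
\end{equation}

\medskip
\noindent\emph{Step 4: from the scale $1$ to the scale $\eps L^{-2}$.} Fix a smooth, radial, nonincreasing function $\psi\ge0$, supported in $B_1$, with $\psi=1-|x|^2$ on $B_{1/2}$. For $t\in[t_1,T]$ put
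$$
\rho(t)=\min\Big\{1,\ \frac{C_2\eps}{L^2}+\frac\kappa4L^2(T-t)\Big\},\qquad Q(t)=\max_{|y|\le2R}\int\psi\Big(\frac{x-y}{\rho(t)}\Big)\bar u(x,t)\dd x.
$$
For large $L$ we have $\rho(t_1)=1$ and $\rho(T)=C_2\eps L^{-2}$. By \eqref{core} and \eqref{t1}, $Q(t_1)\ge(\pi-C\gamma)L^2$. We claim that, for small $\gamma_1\ge2\gamma$, the lower right Dini derivative of $Q$ satisfies
\begin{equation}\label{Q}
D_+Q\ge-C\eps L^2\rho^{-2}\qquad\text{whenever }Q\ge(\pi-\gamma_1)L^2.
\end{equation}

Fix such a time and a maximizing point $y$, and let $\varphi=\psi((\cdot-y)/\rho)$. By \eqref{core}, the disc $B(y,\rho)$ meets $B_{\gamma R}$. So $|y|<2R$, and therefore
\begin{equation}\label{crit}
\int\bar u\,\nabla\varphi=0.
\end{equation}
Again by \eqref{core}, $\int_{B(y,R)}(1-\varphi)\bar u\le2\gamma_1L^2$. Hence $B(y,R)\setminus B(y,\rho/8)$ carries mass at most $128\gamma_1L^2$, and $B(y,\rho/8)$ carries mass at least $2L^2$.

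Let $D=B(y,\rho/2)$. On $B(y,\rho)$, the velocity in \eqref{ubar} differs from $\nabla K\ast(\bar u\mathbf 1_D)$ by at most $C\gamma_1L^2+CL^2/R+CL$. For large $L$ this is at most $C\gamma_1L^2$. Put
$$
I_{\rm in}=\int_D|\nabla\varphi|\bar u,\qquad I_{\rm out}=\int_{\R^2\setminus D}|\nabla\varphi|\bar u.
$$
For $x\in B(y,\rho)\setminus D$ and $x'\in B(y,\rho/8)$, assumption \eqref{K} gives $\nabla\varphi(x)\cdot\nabla K(x-x')\ge\frac\kappa2|\nabla\varphi(x)|$. Thus
$$
\int_{\R^2\setminus D}\bar u\,\nabla\varphi\cdot\nabla K\ast(\bar u\mathbf 1_D)\ge(\kappa-C\gamma_1)L^2I_{\rm out}.
$$
On $D$ we have $\nabla\varphi=-2(x-y)/\rho^2$. Let $\bar x$ be the barycentre of $\bar u\mathbf 1_D$. By \eqref{crit}, $2\rho^{-2}|\bar x-y|\int_D\bar u\le I_{\rm out}$. Symmetrization and the Jensen inequality give
\begin{align*}
\int_D\bar u\,\nabla\varphi\cdot\nabla K\ast(\bar u\mathbf 1_D)&\ge\frac\kappa{\rho^2}\int_D\int_D|x-x'|\,\bar u(x)\bar u(x')\dd x\dd x'\\
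&\ge\frac{2\kappa L^2}{\rho^2}\int_D|x-\bar x|\,\bar u\ \ge\ \kappa L^2(I_{\rm in}-I_{\rm out})_+.
\end{align*}
Altogether, the drift contributes to $\frac{\rm d}{{\rm d}t}\int\varphi\bar u$ at least
$$
\kappa L^2\max\{I_{\rm in},I_{\rm out}\}-C\gamma_1L^2(I_{\rm in}+I_{\rm out})\ge\frac\kappa4L^2\int|\nabla\varphi|\bar u,
$$
provided $\gamma_1$ is small. This compensates for the shrinking of $\varphi$, since $|\varphi_t|\le|\rho'||\nabla\varphi|\le\frac\kappa4L^2|\nabla\varphi|$. The diffusion contributes at least $-C\eps L^2\rho^{-2}$, and \eqref{Q} is proved.

Finally,
$$
\int_{t_1}^T\frac\eps{\rho^2}\dd t\le2s+\frac4{\kappa C_2}.
$$
Take $C_2$ large and $\gamma$ small in terms of $\gamma_1$. Then \eqref{Q} shows that the continuous function $Q$ never reaches the value $(\pi-\gamma_1)L^2$. In particular $Q(T)\ge L^2$. The corresponding disc lies within $|d(T_0)|+2R+1\le5\Lambda L$ of $X_{\Lambda L}(T;x_0)$.
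\end{proof}

\section{Estimates of random initial conditions}\label{sec:rand}

Write $\hat b(\xi)=\int_\T b\,\e^{-i\xi\cdot x}\dd x$, and let $\|b\|_{\mathcal H}^2=P^{-2}\sum_\xi|\hat b(\xi)|^2/S(\xi)$ be the Cameron--Martin norm of $Z$. We use two standard facts, see \cite{Bog98}. First, if a functional $Y(Z)$ is $\sigma$-Lipschitz with respect to this norm, then $\operatorname{Var}Y\le\sigma^2$ and $\PP(Y-\EE Y>y\sigma)\le\e^{-y^2/2}$. Second, the law of $Z+b$ has a density with respect to that of $Z$, whose second moment is $\exp\|b\|_{\mathcal H}^2$. By the Cauchy--Schwarz inequality, every Borel set $\Omega$ thus satisfies
\begin{equation}\label{CM}
\PP(Z\in\Omega)\ge\PP(Z+b\in\Omega)^2\exp\big(-\|b\|_{\mathcal H}^2\big).
\end{equation}
For a deterministic $b\in C(\T)$, let $u_0^b$ be given by \eqref{data} with $Z+b$ in place of $Z$. Note that $u_0^0=u_0$ and $\EE u_0=1$.

\begin{lem}\label{gauss}
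For all $b$, $x_0$, $L\ge1$ and $y>0$,
$$
\PP\big(1+\|u_0^b-\EE u_0^b\|_{x_0,L}\ge y\big)\le C\e^{-cy^2}.
$$
\end{lem}

\begin{proof}
Let $\lambda>0$, and let $\psi$ satisfy $\|\psi\|_{L^1(\T)}\le1$ and $\|\psi\|_{L^2(\T)}\le1/\lambda$. Then
\begin{equation}\label{var}
\operatorname{Var}\int_\T\psi Z=P^{-2}\sum_\xi S(\xi)|\hat\psi(\xi)|^2\le C\lambda^{-2h}.
\end{equation}
Indeed, for $|\xi|+P^{-1}\le1/\lambda$ we use $|\hat\psi|\le1$ and sum the upper bound in \eqref{S}. For the other $\xi$ we use $S\le C\lambda^{2-2h}$ and the Parseval identity. Estimate \eqref{var} applies also to $\psi$ multiplied by a difference quotient of $f$. Hence $\int_\T\psi f(Z+b)$ is $C\lambda^{-h}$-Lipschitz.

Put $w=u_0^b-\EE u_0^b$. Let $\varphi$ be supported in a disc of radius $2\lambda$, with $|\nabla\varphi|\le1/\lambda$. Let $\lambda^2\psi$ be the periodization of $\varphi$ minus its mean. Then $\lambda^{-2}\int\varphi w$ is the variable $\int_\T\psi f(Z+b)$, centred. Moreover, $\psi/C$ satisfies the two conditions above: this is clear for $\lambda\le P$, while $|\psi|\le C/(\lambda P)$ for $\lambda>P$. It follows that $[w]_{x,\lambda}$ is $C\lambda^{-h}$-Lipschitz.

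To bound its mean, we expand $\varphi\in\cT(x,\lambda)$ in a Fourier series:
$$
\varphi=\sum_{n\in\Z^2}\varphi_ne_n,\qquad e_n(z)=\chi_\lambda(z-x)\e^{in\cdot(z-x)/\lambda},\qquad\sum_n(1+|n|)^6|\varphi_n|^2\le C.
$$
The variables $Y_n=\lambda^{-2}\int e_nw$ satisfy $\EE|Y_n|^2\le C(1+|n|)^2\lambda^{-2h}$. Thus
$$
\EE[w]_{x,\lambda}^2\le C\sum_n(1+|n|)^{-6}\EE|Y_n|^2\le C\lambda^{-2h},
$$
and therefore $\PP([w]_{x,\lambda}>y\lambda^{-h})\le C\e^{-cy^2}$.

Up to a constant factor, the supremum defining $\|w\|_{x_0,L}$ can be restricted to $\lambda\in2^\Z$ and $x\in\frac\lambda4\Z^2$. We have $\theta_L=\lambda^{-h}\Theta^{h/2}$, where $\Theta=(L+|x|+\lambda)^2/(L\lambda)\ge1$. On this set of pairs,
$$
\sum_{\lambda,x}\Theta^{-4}\le C\sum_\lambda\frac{L^4\lambda^2}{(L+\lambda)^6}\le C.
$$
Hence $\sum_{\lambda,x}\exp(-cy^2\Theta^h)\le C\e^{-cy^2/2}$ for $y\ge1$, which proves the lemma.
\end{proof}

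\begin{lem}\label{cost}
There are $t_*\ge2$ and $C_3\ge1$ such that, if $T\ge t_*$ and $C_3\e^{T/h}\le L\le P/10$, then for each $x_0$ condition \eqref{close} holds with probability at least $\frac14\exp(-C\e^{-2T}L^{2h})$.
\end{lem}

\begin{proof}
By \eqref{S}, $c\le\operatorname{Var}Z(0)\le C$. So the function $\bar f(y)=\EE f(Z(0)+y)$ is smooth and odd, with $\bar f'(0)\ge c$, and its derivatives are bounded uniformly in $P$. For $T\ge t_*$ and $t_*$ large, we may therefore define
$$
b=\bar f^{-1}\big(v(\cdot-x_0,0)-1\big).
$$
On $\T$, this function is supported in a disc of radius $3L$, and $L^j|D^jb|\le C\e^{-T}$ for $j\le3$. By \eqref{S}, $1/S(\xi)\le CL^{2h-2}(1+L|\xi|)^6$. Hence $\|b\|_{\mathcal H}^2\le C\e^{-2T}L^{2h}$.

Since $v$ has mean $1$, we have $\EE u_0^b=v(\cdot-x_0,0)$. By Lemma~\ref{gauss}, the datum $u_0^b$ satisfies \eqref{close} with probability at least $\frac12$ once $\eta C_3^h$ is large. It remains to apply \eqref{CM}.
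\end{proof}

\section{Proofs of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{perm}]
We use Section~\ref{sec:up} with $v\equiv1$. For $t'\le t$ we have $q(0,L,t')=2^hh^{-3/2}A_L(x_0,t')\le\frac12$. So \eqref{H} holds on $[0,t]$, by \eqref{claim}. At the pair $(0,L)$ the velocity $\Xi$ vanishes and $g\tau\le Cq^2$. For $\varphi\in\cT(0,L)$, Lemma~\ref{deriv} gives
$$
\Big|\frac{\rm d}{{\rm d}t'}\Big(\e^{-t'}\int\varphi w(t')\Big)\Big|\le C(h)L^2\e^{-t'}A_L(x_0,t')^2=C(h)L^2\e^{t'-2t}A_L(x_0,t)^2.
$$
We integrate over $[0,t]$ and multiply by $\e^t$.
\end{proof}

In the remaining proofs we fix a time $T\ge t_*$ and write $M=M(T)$ and $A_L(x_0)=A_L(x_0,T)$. We denote by $Y_L$ the inverse of the diffeomorphism $x_0\mapsto X_L(T;x_0)$. It commutes with translations by periods.

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The upper bound.} By \eqref{per}, all points are $L$-regular when $L$ is large. For $y\in\T$, let $\cL(y)$ be the least $L\in\{1,2,4,\dots\}$ such that $Y_{L'}(y)$ is $L'$-regular for all dyadic $L'\ge L$. By Corollary~\ref{reg}, $\cL(y)\ge2$ and
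\begin{equation}\label{ball}
\int_{B(y,r)}u(T)\le C\max\{r,\cL(y)\}^2\qquad\text{for all }r>0.
\end{equation}
We claim that, for every dyadic $L$,
\begin{equation}\label{tail}
\EE\Big[P^{-2}\int_{\{y\in\T:\ \cL(y)=L\}}u(y,T)\dd y\Big]\le C\exp\big(-c(L^2/M)^h\big).
\end{equation}

Comparing the weights, we see that
\begin{equation}\label{comp}
A_{L/2}(x_0')+A_L(x_0')\le CA_L(x_0)\qquad\text{if }|x_0-x_0'|\le6L.
\end{equation}
Let $\cL(y)=L$. Then $Y_L(y)$ is $L$-regular, and $Y_{L/2}(y)$ is not $L/2$-regular. By Corollary~\ref{reg}(b), these two points are within $6L$ of each other. So $A_L(Y_L(y))\ge c$.

Divide $\T$ into at most $C\max\{1,P^2/L^2\}$ squares of diameter at most $L$. Suppose that one of them contains $Y_L(y)$ for some $y$ with $\cL(y)=L$. By \eqref{comp}, $A_L\ge c$ at its centre. By Lemma~\ref{gauss}, this has probability at most $C\exp(-c\e^{-2T}L^{2h})$. Moreover, by Corollary~\ref{reg}, the image of this square under $X_L(T;\cdot)$ lies in $B(y,6L)$ and carries mass at most $\min\{CL^2,P^2\}$. Summing over the squares, we get \eqref{tail}.

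Let now $r\le c_*\sqrt m$ with $c_*$ small. By \eqref{ball}, $\int_{B(y,r)}u(T)\ge m$ implies $\cL(y)\ge c\sqrt m$. Summing \eqref{tail} over dyadic $L\ge c\sqrt m$, we obtain the upper bound in \eqref{PS}.

\medskip
\emph{The lower bound.} Let $M\le m\le c_*P^2$ and $L=C_3\sqrt m$. For small $c_*$, Lemma~\ref{cost} applies. Choose at least $cP^2/L^2$ points $x_i\in\T$ at mutual distances greater than $12\Lambda L$. For each $x_i$ which satisfies \eqref{close}, Theorem~\ref{spike} provides a disc $\mathcal B_i$ of mass at least $L^2$. By Corollary~\ref{reg}(b), $Y_{\Lambda L}(\mathcal B_i)$ lies within $6\Lambda L$ of $x_i$. So these discs are disjoint in $\T$.

If $r\ge2C_2\eps/m$, then $B(x,r)\supset\mathcal B_i$ for each $x\in\mathcal B_i$. Hence all the mass of $\mathcal B_i$ is counted in the mass function, and Lemma~\ref{cost} gives
$$
\cF(m,r,T)\ge\frac{L^2}{P^2}\sum_i\PP\big(x_i\text{ satisfies \eqref{close}}\big)\ge c\exp\big(-C(m/M)^h\big).
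$$
Since $m\ge M$, the factor $c$ can be absorbed in the exponent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Lp}]
Let $r=C_*\eps/M$, and let $u_r(x)$ be the average of $u(T)$ over $B(x,r)$. The H\"older and Young inequalities give $\int_\T u\,u_r^{p-1}\le\int_\T u^p$. Hence
$$
\EE\Big[P^{-2}\int_\T u(T)^p\Big]\ge\Big(\frac M{\pi r^2}\Big)^{p-1}\cF(M,r,T),
$$
and the lower estimate follows from the lower bound just proved.

For the upper estimate, fix $y$, and let $L=\cL(y)$ and $X=X_L(\cdot\,;Y_L(y))$. Since $\nabla K$ is bounded, Corollary~\ref{reg}(a) gives $|\nabla K\ast u-X'(t)|\le CL^2$ on $B(X(t),L)$. Put $\rho=\eps L^{-2}$ and
$$
\hat u(x,t')=u\big(X(t)+\rho x,t\big),\qquad t=T+\rho^2t'/\eps.
$$
In $B_1\times(-1,0]$, this function solves $\hat u_{t'}=\Delta\hat u-\nabla\cdot(\hat uW)$ with $|W|\le C$. By the local boundedness estimate for nonnegative solutions of such equations \cite{AS67}, $\hat u(0,0)$ is at most $C$ times the integral of $\hat u$ over this cylinder. Using Corollary~\ref{reg}(a) once more, we get
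$$
u(y,T)\le C\rho^{-2}L^2=C\eps^{-2}\cL(y)^6.
$$
By \eqref{tail},
$$
\EE\Big[P^{-2}\int_\T u(T)^p\Big]\le C\sum_{L\text{ dyadic}}\Big(\frac{CL^6}{\eps^2}\Big)^{p-1}\exp\big(-c(L^2/M)^h\big)\le C_p\Big(\frac{M^3}{\eps^2}\Big)^{p-1}.
$$
Since $M^3=\e^{6T/h}$, the proof is complete.
\end{proof}

\end{document}
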